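\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theononumber}{Theorem}
\newtheorem*{conjnonumber}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\Gl}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\de}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
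\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\onto}{\twoheadrightarrow}

\title{Picard-Vessiot torsors and free differential Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study differential fields $K$ of characteristic zero with nonzero derivation that have finite, nonzero transcendence degree over a differential subfield. For an arbitrary field of constants $k$, we show that a differential embedding problem of finite type over $K$ is solvable if and only if the underlying torsor lifts to a torsor that is geometrically integral over $k$. In particular, every connected linear algebraic group over $\QQ$ is a differential Galois group over $\QQ(x)$. For $k$ algebraically closed, we deduce that the absolute differential Galois group of $K$ is free if and only if the absolute Galois group of $K$ is free of rank $|K|$. This contains Matzat's conjecture as a special case. We also prove the analog of that conjecture for every connected Riemann surface.
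\end{abstract}

\maketitle

\section{Introduction}

In this paper, we extend Matzat's conjecture to a large class of differential fields, and we determine which fields in this class have a free absolute differential Galois group. The conjecture, by now a theorem, is the following statement.

\begin{conjnonumber}[Matzat]
Let $K$ be a function field in one variable over an algebraically closed field $k$ of characteristic zero, with a nonzero $k$-derivation. Then the absolute differential Galois group of $K$ is free on a set of cardinality $|K|$.
\end{conjnonumber}

Bachmayr, Harbater, Hartmann and Wibmer proved this for $K=k(x)$ with $k$ of infinite transcendence degree, first for countable $k$ (\cite{BHHW21a}) and then in general (\cite{BHHW21b}). Wibmer passed from $k(x)$ to its finite extensions (\cite{Wib23}), and Feng and Wibmer completed the proof by removing the hypothesis on the transcendence degree (\cite{FW22}).

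Our results hold for differential fields with sufficiently many discrete valuations transversal to the derivation. We call these fields \emph{rich} (Definition~\ref{defi: rich}). By Proposition~\ref{prop: examples}, they include:
\begin{itemize}
\item every differential field with nonzero derivation that has finite, nonzero transcendence degree over some differential subfield;
\item the field of meromorphic functions on any connected Riemann surface, with the derivation given by a nonzero meromorphic vector field.
\end{itemize}
The first class contains $k(x)$ for every field $k$ of characteristic zero, the function field of every variety with a nonzero rational vector field, and all algebraic extensions of these fields. We prove the following (see Theorem~\ref{theo: free}):

\begin{theononumber}
Let $K$ be a rich differential field with algebraically closed field of constants. Then the absolute differential Galois group of $K$ is a free proalgebraic group if and only if the absolute Galois group of $K$ is a free profinite group of rank $|K|$. In that case it is free on a set of cardinality $|K|$.
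\end{theononumber}

Together with Douady's theorem, this gives a new proof of Matzat's conjecture. It also gives freeness for fields such as $\overline{\C(x)}(e^x)$, and for the field of meromorphic functions on any noncompact connected Riemann surface (Corollary~\ref{cor: Riemann}). Among function fields in any number of variables, we list those for which the group is free (Corollary~\ref{cor: function fields}). Whether or not it is free, it depends on the derivation only through the field of constants (Theorem~\ref{theo: independent}). The theorem fails for general differential fields of infinite transcendence degree (Remark~\ref{rem: sharp}).

All of this is deduced from a necessary and sufficient condition for a differential embedding problem to be solvable, in which the field of constants $k$ is arbitrary. The spectrum of a Picard-Vessiot ring is a torsor under the differential Galois group, and this torsor is \emph{regular}, i.e., geometrically integral over $k$. It turns out that there is no further obstruction (see Theorem~\ref{theo: main}, which also covers proalgebraic groups):

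\begin{theononumber}
Let $K$ be a rich differential field with field of constants $k$. Let $G\onto H$ be an epimorphism of linear algebraic groups over $k$, and let $S/K$ be a Picard-Vessiot ring with group $H$. If $\spec(R)$ is a regular $G$-torsor over $K$ that lifts $\spec(S)$, then the derivation of $S$ extends to $R$ in such a way that $R$ is a Picard-Vessiot ring with group $G$.
\end{theononumber}

Taking $H=1$ shows that every connected linear algebraic group over any field $k$ of characteristic zero is a differential Galois group over $k(x)$. For algebraically closed $k$, this is a theorem of Mitschi and Singer (\cite{MS96}), who also treated differential fields of finite transcendence degree over $k$; see Singer's appendix to \cite{FLLN26} for differentially finitely generated fields, and \cite{Hrt05} for disconnected groups over $k(x)$. For other constants, Bachmayr, Harbater, Hartmann and Pop solved the inverse problem and all split embedding problems over $k(x)$ when $k$ is a large field of infinite transcendence degree (\cite{BHHP21}). We remove their hypothesis on the transcendence degree (Corollary~\ref{cor: large}). Over $\QQ(x)$ we do not realize all disconnected groups. We show that doing so is equivalent to solving the regular inverse Galois problem for finite group schemes, which is open (Corollary~\ref{cor: RIGP}).

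The proof uses neither differential patching nor specialization of differential Galois groups. We prescribe the polar parts of a differential equation at finitely many places, in such a way that the local Galois groups force the global one to be large. This strategy is due to Cook, Mitschi and Singer (\cite{CMS05}). They used it, over $k(x)$ with $k$ algebraically closed, to realize groups whose identity component is semisimple with factors of type $A$, $C$, $D$, $E_6$ or $E_7$. The simple poles with generic semisimple and with regular nilpotent residue are taken from their paper. Our double pole appears there for $\operatorname{SL}_2$, and in general it is modeled on the irregular singularity of the connection of Frenkel and Gross (\cite{FG09}). We use it to exclude parabolic subgroups in all types at once. The further points needed here are that the method works on an arbitrary torsor, for an arbitrary kernel, at places with nonconstant residue field, and relative to a Picard-Vessiot extension of infinite rank. For the passage from embedding problems to freeness we rely on \cite{BHHW21a} and \cite{Wib20}.

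The equations that we construct are in general irregular. For the regular singular variant of Matzat's conjecture, which we do not address, see \cite{Wib24} and \cite{BW26}.

\section{Preliminaries}

All fields have characteristic zero. Throughout, $K$ is a differential field with derivation $\de$ and field of constants $k$. We fix an algebraic closure $\bar K$ of $K$. Its field of constants $\bar k$ is an algebraic closure of $k$. Since $k$ is algebraically closed in $K$, we have $K\otimes_k\bar k=K\bar k$.

\subsection{Proalgebraic groups and torsors}\label{subsec: torsors}

We follow the terminology of \cite{Wib20}. A \emph{proalgebraic group} is an affine group scheme, and it is \emph{algebraic} if it is of finite type. An \emph{epimorphism} is a faithfully flat homomorphism. A closed normal subgroup $W$ of $G$ is \emph{coalgebraic} if $G/W$ is algebraic. The \emph{rank} of $G\neq 1$ is the least cardinality of a family of coalgebraic subgroups such that every coalgebraic subgroup contains a member of the family, and the trivial group has rank zero. The rank is at most one if $G$ is algebraic, and it equals $\dim_k k[G]$ otherwise. We write $G^0$ for the identity component, $\pi_0(G)=G/G^0$, and $\g,\n$ for the Lie algebras of $G,N$.

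For $k$ algebraically closed, the \emph{free proalgebraic group} on a set $X$ is characterized by the property that its homomorphisms to an algebraic group $G$ correspond to the maps $X\to G(k)$ that send almost all elements to $1$.

Let $G$ be a proalgebraic group over $k$. A \emph{$G$-torsor} over $K$ is a nonempty affine $K$-scheme $P=\spec K[P]$ with a right action of $G_K$ such that $P\times G_K\to P\times P$ is an isomorphism. If $G\onto H$ has kernel $N$, then $P/N=\spec K[P]^N$ is an $H$-torsor. A \emph{lift} of an $H$-torsor $Q$ is a $G$-torsor $P$ together with an isomorphism $P/N\simeq Q$.

Suppose that $N$ is algebraic. Then there is a coalgebraic subgroup $W$ of $G$ with $W\cap N=1$. Put $G_1=G/W$ and $H_1=G/WN$, and let $Q_1$ be the $H_1$-torsor induced by $Q$. The epimorphism $G_1\onto H_1$ of algebraic groups again has kernel $N$. We have
\begin{equation}\label{eq: fiber}
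G=G_1\times_{H_1}H\qquad\text{and}\qquad P=P_1\times_{Q_1}Q
\end{equation}
for every lift $P$ of $Q$, where $P_1=P/W$. Conversely, every lift $P_1$ of $Q_1$ gives a lift of $Q$ by this formula.

We call a torsor $P$ \emph{regular} if $K[P]\otimes_k\bar k$ is an integral domain. Equivalently, $K[P]$ is an integral domain and $k$ is algebraically closed in its fraction field $K(P)$.

\begin{lemma}\label{lemma: regular}
A $G$-torsor $P$ is regular if and only if $P/G^0$ is regular. In particular, every torsor under a connected group is regular.
\end{lemma}

\begin{proof}
One direction holds because $K[P/G^0]\subseteq K[P]$. If $P/G^0$ is regular, then the domain $E=K[P/G^0]\otimes_k\bar k$ is integral over $K$, and so it is a field. The spectrum of $K[P]\otimes_k\bar k$ is a $G^0$-torsor over $E$. It becomes isomorphic to $G^0$ over an extension field of $E$, and hence it is integral.
\end{proof}

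\subsection{Differential Galois theory}\label{subsec: dgt}

We refer to \cite{vdPS03}, and to \cite{AMT09} and \cite[Section~2.2]{BHHW21a} for general constants and infinite families of equations. A \emph{Picard-Vessiot extension} $L/K$ is a differential field extension with constants $k$ that is generated by fundamental solution matrices $Y_i$ for some family of equations $\de(y)=A_iy$ over $K$. Its \emph{Picard-Vessiot ring} is generated over $K$ by the entries of the $Y_i$ and the elements $\det(Y_i)^{-1}$. This ring is differentially simple. Its spectrum is a torsor under the proalgebraic group $\gal(L/K)$, and we call it the \emph{torsor of $L/K$}. It is regular, because elements that are algebraic over $k$ are constant.

The least cardinality of a family of equations defining $L/K$ is the \emph{rank} of $L/K$. It equals the rank of $\gal(L/K)$ by \cite[Lemma~3.3]{BHHW21a}, and it is at most $|K|$. If $k$ is algebraically closed, the group attached to the family of all equations over $K$ is the \emph{absolute differential Galois group} of $K$.

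A \emph{connection} on a $G$-torsor $P$ is a derivation of $K[P]$ that extends $\de$ and commutes with the action of $G$. (Torsors with a connection are the differential torsors of \cite{BHHW18}.) We speak of a \emph{Picard-Vessiot connection} if $K[P]$ is a domain and $K(P)$ has constants $k$. In that case $K[P]$ is a Picard-Vessiot ring with group $G$. Indeed, if $G\subseteq\Gl_n$ is algebraic, then $P$ embeds equivariantly into $\Gl_{n,K}$ by Hilbert's Theorem~90. Thus $K[P]=K[Y,\det(Y)^{-1}]$, where $\de(Y)Y^{-1}$ is invariant and so has entries in $K$. The torsor isomorphism identifies the constants of $K[P]\otimes_KK[P]$ with $k[G]$. The general case follows by passing to the limit.

\begin{lemma}\label{lemma: connections}
Let $\alpha\colon G\onto H$ be an epimorphism of algebraic groups over $k$ with kernel $N$, where $G\subseteq\Gl_n$. Let $P$ be a $G$-torsor over $K$, and fix a connection on $P/N$. Use a point of $P(\bar K)$ to identify $K[P]\otimes_K\bar K$ with $\bar K[G]=\bar K[X,\det(X)^{-1}]$. Then the connections on $P$ that extend the given one are defined by $\de(X)=AX$, where $A$ runs through a coset $A_0+V$. Here $A_0\in\g(\bar K)$, and $V$ is a $K$-subspace of $\n(\bar K)$ that spans $\n(\bar K)$ over $\bar K$.
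\end{lemma}

\begin{proof}
Connections on the trivial torsor $G_{\bar K}$ correspond to matrices $A\in\g(\bar K)$. Such a connection extends the given one if and only if $d\alpha(A)$ has a prescribed value. So these connections form an affine space under $\n(\bar K)$. The action of $\gal(\bar K/K)$ on $K[P]\otimes_K\bar K$ induces a semi-affine action on this space, with open stabilizers, and the fixed points are the connections defined on $P$. The average of an orbit is a fixed point $A_0$. The space $V$ of fixed vectors for the associated semilinear action spans $\n(\bar K)$, by Galois descent.
\end{proof}

Now let $F$ be a differential field with algebraically closed constants $C$. Let $G\subseteq\Gl_n$ be an algebraic group over $C$ and let $A\in\g(F)$. The quotient of $F[G]$, with $\de(X)=AX$, by any maximal differential ideal is a Picard-Vessiot ring for $\de(y)=Ay$. So the Picard-Vessiot extension $L$ contains a fundamental solution matrix $Y\in G(L)$, and $\sigma\mapsto Y^{-1}\sigma(Y)$ identifies $\gal(L/F)$ with a closed subgroup of $G$ of dimension $\trdeg(L/F)$. We denote this subgroup by $\gal(A/F)$. It is well defined up to conjugation by $G(C)$. A homomorphism $\pi$ of algebraic groups maps $\gal(A/F)$ onto $\gal(d\pi(A)/F)$.

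\begin{lemma}\label{lemma: base change}
Let $F'/F$ be a differential field extension with algebraically closed constants $C'$. Then $\gal(A/F')$ is conjugate under $G(C')$ to a subgroup of $\gal(A/F)_{C'}$.
\end{lemma}

\begin{proof}
A maximal differential ideal of $F[G]$ defines a $\gal(A/F)$-torsor $Z\subseteq G_F$. It is contained in a maximal differential ideal of $F'[G]$. The resulting fundamental solution matrix $Y'$ over $F'$ is a point of $Z$, and so is $\sigma(Y')$ for every differential automorphism $\sigma$ over $F'$. Hence $Y'^{-1}\sigma(Y')$ is a point of $\gal(A/F)$.
\end{proof}

A \emph{differential embedding problem} $(G\onto H,\ L/K)$ consists of an epimorphism of proalgebraic groups over $k$ and a Picard-Vessiot extension with group $H$. A \emph{solution} is a Picard-Vessiot extension of $K$ with group $G$ that contains $L$, such that the given epimorphism is the restriction map. The problem is \emph{of finite type} if $G$ is algebraic, and \emph{split} if $G\onto H$ has a homomorphic section. We will use the following criterion.

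\begin{theo}[{\cite[Theorem~3.7]{BHHW21a}}]\label{theo: criterion}
Suppose that $k$ is algebraically closed. The absolute differential Galois group of $K$ is free on a set of cardinality $|K|$ if and only if all differential embedding problems $(G\onto H,\ L/K)$ with algebraic kernel and $\rank(L/K)<|K|$ are solvable.
\end{theo}

\section{Differential equations with prescribed polar parts}

The goal of this section is Proposition~\ref{prop: key}, which finds a matrix with large differential Galois group in a coset $A_0+V$ as in Lemma~\ref{lemma: connections}. We first provide the places at which polar parts will be prescribed, and then study the local Galois groups.

\subsection{Transversal valuations}

\begin{defi}\label{defi: rich}
Let $w$ be a discrete valuation on a differential field, trivial on $\QQ$, with valuation ring $\OO_w$ and maximal ideal $\m_w$. We call $w$ \emph{transversal} if $\de(\OO_w)\subseteq\OO_w$ and $\de(\m_w)\nsubseteq\m_w$. The differential field $K$ is \emph{rich} if it is algebraic over a differential subfield $K_0$ with the following property:
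\begin{itemize}
\item[$(*)$] For every finite extension $E/K_0$ and every subset $\Sigma\subseteq E$ with $|\Sigma|<|K_0|$, there is a transversal valuation $w$ on $E$ such that $\Sigma\subseteq\OO_w$ and $K_0$ is $w$-adically dense in $E$.
\end{itemize}
\end{defi}

\begin{prop}\label{prop: examples}
The differential field $K$ is rich in each of the following cases:
\begin{enumerate}[(a)]
\item The derivation of $K$ is nonzero, and $K$ has finite, nonzero transcendence degree over a differential subfield $F$.
\item $K$ is the field of meromorphic functions on a connected Riemann surface $X$, and $\de$ is a nonzero meromorphic vector field.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $x_1,\dots,x_m$ be a transcendence basis of $K/F$, and let $K_0$ be generated over $F$ by the $x_i$ and the $\de(x_i)$. This is a finite extension of $F(x_1,\dots,x_m)$ and a differential subfield of $K$, with nonzero derivation. Put $\kappa=|F|=|K_0|$ and $D=F(x_1,\dots,x_{m-1})$. Let $E$ and $\Sigma$ be as in $(*)$. By a place we mean a place of the one-variable function field $E/D$.

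The ring $\OO_w$ is stable under $\de$ for almost all places $w$. To see this, take a finitely generated $F$-subalgebra of $E$ that contains $x_1,\dots,x_{m-1}$ and has fraction field $E$. After inverting one element, it is normal and stable under $\de$. Inverting the nonzero elements of $F[x_1,\dots,x_{m-1}]$ then gives the coordinate ring of a normal affine curve over $D$. Almost all $\OO_w$ are localizations of this ring.

Next choose a primitive element $\theta$ for $E/K_0$ that is transcendental over $D$ and has $\de(\theta)\neq0$. This is possible: given a primitive element $\theta_0$, each of the two conditions fails for $\theta_0+a$ only if $a$ lies in a proper affine $\QQ$-subspace of $K_0$. Let $p$ be the minimal polynomial of $\theta$ over $K_0$. Call a place $w$ \emph{bad} if $\OO_w$ is not stable under $\de$, or if $w$ is a pole of an element of $\Sigma$, a pole of a coefficient of $p$, or a zero of the discriminant of $p$. Call $c\in F$ \emph{bad} if $\theta-c$ vanishes at a bad place. There are fewer than $\kappa$ bad places, and hence fewer than $\kappa$ bad elements.

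We claim that there is a $c_0\in F$ with $\de(c_0)\neq\de(\theta)$ such that $c_0+\QQ$ contains only finitely many bad elements. If $\kappa$ is countable, take $c_0=0$. In general, the set of $c\in F$ with $\de(c)\ne\de(\theta)$ has cardinality $\kappa$: if it omits an element $c_1$, then it contains $c$ or $c+c_1$ for every $c\in F$. So if $\kappa$ is uncountable, this set is a union of $\kappa$ cosets of $\QQ$, and one of them contains no bad element. This proves the claim.

The element $\de(\theta)-\de(c_0)$ has finitely many zeros. We can therefore choose $c\in c_0+\QQ$, not bad, such that $\theta-c$ vanishes at none of them. Let $w$ be a zero of $\theta-c$. Then $w$ is not bad, and $\de(\theta-c)=\de(\theta)-\de(c_0)$ is a unit at $w$. Thus $w$ is transversal and $\Sigma\subseteq\OO_w$. Moreover, $c$ is a simple root of $p$ modulo $\m_w$. By Hensel's lemma, $\theta$ lies in the completion of $K_0$, and so $K_0$ is dense in $E$.

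(b) Take $K_0=K$, which has cardinality $|\C|$. Write $E=K(\theta)$, let $p$ be the minimal polynomial of $\theta$, and write the elements of $\Sigma$ as polynomials in $\theta$ over $K$. A nonzero meromorphic function or vector field has only countably many zeros and poles. Hence there is a point of $X$ at which the coefficients of all these polynomials are holomorphic, and at which $\de$ and the discriminant of $p$ are holomorphic and nonzero. A holomorphic root of $p$ near this point embeds $E$ into the field of germs of meromorphic functions there. The order of vanishing is the required valuation.
\end{proof}

Case (a) includes every $K$ with nonzero derivation that is differentially finitely generated and not algebraic over a differential subfield $F_0$. If $y_1,\dots,y_r$ is a nonempty differential transcendence basis, take $F=F_0\langle\de(y_1),y_2,\dots,y_r\rangle$; if the basis is empty, take $F=F_0$.

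In what follows, fields of Laurent series in $t$ carry the derivation $d/dt$.

\begin{lemma}\label{lemma: Taylor}
Let $K$ be rich, with $K_0$ as in Definition~\ref{defi: rich}. Let $E\subseteq\bar K$ be finite over $K_0$, let $\Sigma\subseteq\bar K$ with $|\Sigma|<|K|$, and let $r\geq1$. Put $F=E\bar k(\Sigma)$. Then there are fields $C_1,\dots,C_r$ and differential embeddings $\phi_i\colon F\to\bar C_i((t))$ such that
\begin{enumerate}[(i)]
\item $\phi_i(E)\subseteq C_i((t))$ and $\phi_i(\Sigma)\subseteq\bar C_i[[t]]$ for all $i$;
\item the image of $K_0$ in $\prod_iC_i((t))$ is dense.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the minimal polynomials over $K_0$ of the elements of $\Sigma$. Let $\Sigma'\subseteq K_0$ consist of their coefficients and the inverses of their discriminants, so that $|\Sigma'|<|K_0|$. Apply $(*)$ repeatedly to obtain valuations $w_1,\dots,w_r$ on $E$, after each step adding to $\Sigma'$ an element of $K_0$ with a pole at the valuation just chosen. Then the restrictions of the $w_i$ to $K_0$ are pairwise inequivalent.

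Let $C_i$ be the residue field of $w_i$. The Taylor map
\[
\phi_i\colon\OO_{w_i}\to C_i[[t]],\qquad a\mapsto\sum_{j\geq0}\big(\de^j(a)\bmod\m_{w_i}\big)\frac{t^j}{j!},
\]
is a homomorphism of differential rings. It induces the identity on residue fields, and by transversality it sends a uniformizer to a uniformizer. So it identifies $C_i((t))$ with the completion of $E$, which is also the completion of $K_0$. Weak approximation gives (ii).

Extend $\phi_i$ to an embedding of $F$ into an algebraic closure of $\bar C_i((t))$. The extension is differential because $F/E$ is algebraic. It therefore maps $\bar k$ into $\bar C_i$, and it maps $\Sigma$ into $\bar C_i[[t]]$ by Hensel's lemma.
\end{proof}

\begin{lemma}\label{lemma: extend}
Let $\phi\colon F\to C((t))$ be an embedding of differential fields. Let $M/F$ be a Picard-Vessiot extension for a family of equations whose coefficients are mapped into $C[[t]]$. Then $\phi$ extends to a differential embedding $M\to C'((t))$, for some algebraically closed field $C'\supseteq C$.
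\end{lemma}

\begin{proof}
Let $S$ be the Picard-Vessiot ring, and let $D$ be the ring of constants of the nonzero ring $S'=S\otimes_FC((t))$. Each equation of the family has a fundamental solution matrix $Y$ over $S$ and another one, $Z$, over $C[[t]]$. Since $Z^{-1}Y$ is an invertible matrix over $D$, the map $C((t))\otimes_CD\to S'$ is surjective. It is injective because a differential field is linearly disjoint, over its constants, from the constants of any differential ring extension. A $C$-homomorphism from $D$ to an algebraically closed field $C'$ now gives a differential homomorphism $S\to S'\to C'((t))$. This is injective since $S$ is differentially simple, and so it extends to $M$.
\end{proof}

\subsection{Local differential Galois groups}\label{subsec: local}

Let $C$ be an algebraically closed field, let $G\subseteq\Gl_n$ be a connected algebraic group over $C$, and let $N$ be a connected closed normal subgroup. Let $\Rad(N)$ be its radical, $U$ its unipotent radical and $T$ a maximal torus of $N$. We choose the following elements of $\n$.
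\begin{itemize}
\item Let $s=\sum_jc_j\,d\lambda_j(1)$, where the $\lambda_j$ form a basis of the cocharacter group of $T$, and where $1,c_1,c_2,\dots\in\bar\QQ$ are linearly independent over $\QQ$. Then $d\chi(s)\notin\ZZ$ for every nontrivial character $\chi$ of $T$.
\item Let $\mathfrak l$ be a semisimple Levi subalgebra of $\n$, with a Cartan subalgebra and a system of simple roots. Let $e$ be a sum of nonzero root vectors, one for each simple root. Let $f$ be a sum of nonzero root vectors, one for the lowest root of each simple factor of $\mathfrak l$.
\item Let $u_1,\dots,u_d$ be a basis of $\Lie(U)$.
\end{itemize}
The matrices $e,u_1,\dots,u_d$ are nilpotent. The polar parts that we will prescribe are
\begin{equation}\label{eq: polar}
\frac st,\qquad\frac et,\qquad\frac{u_1}t,\ \dots,\ \frac{u_d}t,\qquad\frac e{t^2}+\frac ft.
\end{equation}
We need two facts about a semisimple Lie algebra (\cite[Section~5]{Kos59}). A nilpotent element of a Borel subalgebra is regular if and only if its components in all the simple root spaces are nonzero. A regular nilpotent element lies in exactly one Borel subalgebra.

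\begin{lemma}\label{lemma: local}
Let $A\in\g(C((t)))$ and $I=\gal(A/C((t)))$. The following hold, where congruences are modulo $\g(C[[t]])$.
\begin{enumerate}[(a)]
\item If $A\equiv s/t$, then $I$ is conjugate to $T$.
\item If $A\equiv u/t$ for a nilpotent matrix $u\in\g$, then $I$ is conjugate to $\exp(Cu)$.
\item If $A\equiv e/t^2+f/t$, then no conjugate of $I$ lies in a proper parabolic subgroup of $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b), write $\xi$ for the residue. No positive integer is an eigenvalue of $\ad(\xi)$ on $\g$. Suppose that $A=\xi/t+at^{m-1}+O(t^m)$ with $m\geq1$ and $a\in\g$. The gauge transformation by $\exp(t^mz)\in G(C[[t]])$, with $z\in\g$, replaces $a$ by $a+(m-\ad(\xi))(z)$, and this vanishes for suitable $z$. The product of these transformations converges in $G(C[[t]])$, so we may assume that $A=\xi/t$.

In (a) we then have $I\subseteq T$. If a character $\chi$ of $T$ is trivial on $I$, then $\de(y)=d\chi(s)y/t$ has a nonzero solution in $C((t))$. Thus $d\chi(s)\in\ZZ$ and $\chi=1$. So $I=T$. In (b), $\exp(u\log t)$ is a fundamental solution matrix, and the assertion follows since $\log t$ is transcendental over $C((t))$.

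For (c), the action of $G$ on $\n/\Lie(\Rad(N))\simeq\mathfrak l$ gives a homomorphism from $G$ to the adjoint group of $\mathfrak l$. Its differential is the identity on $\mathfrak l$, and it maps proper parabolic subgroups of $N$ onto proper parabolic subgroups. So we may assume that $G=N$ is semisimple.

Suppose that $I$, computed from a fundamental solution matrix $Y$ in $G$, lies in a proper parabolic subgroup $J$. The point $YJ$ of $G/J$ is then fixed by the Galois group, and so it is defined over $C((t))$. As $G/J$ is projective and $G\to G/J$ is Zariski locally trivial, this point equals $gJ$ for some $g\in G(C[[t]])$. Thus $g^{-1}Y$ is a point of $J$, and its logarithmic derivative $g^{-1}Ag-g^{-1}\de(g)$ lies in $\Lie(J)\otimes_CC((t))$. Multiplying by $t^2$, we find that
\[
g^{-1}(e+tf)g\in\Lie(J)\otimes_CC[[t]]+t^2\g(C[[t]]).
\]
After replacing $J$ by $g(0)Jg(0)^{-1}$ and $g$ by $g\,g(0)^{-1}$, we have $g=1+tz+O(t^2)$ with $z\in\g$. Hence
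\[
e\in\Lie(J)\qquad\text{and}\qquad f+[e,z]\in\Lie(J).
\]
Now $e$ lies in a Borel subalgebra of $\Lie(J)$, which is a Borel subalgebra of $\g$, and this must be the standard one since $e$ is regular. So $\Lie(J)$ is a proper standard parabolic subalgebra. Its elements therefore have zero component in the lowest root space of some simple factor. But $f$ has a nonzero component in that root space, while $[e,z]$ has none. This is a contradiction.
\end{proof}

The local groups are only known up to conjugacy. The next lemma shows that this is enough.

\begin{lemma}\label{lemma: generation}
Let $G'$ be a closed subgroup of $G$ with $G'N=G$, and let $N'\subseteq N$ be a closed normal subgroup of $G'$. Suppose that $N'$ contains a $G$-conjugate of each of the groups $T$, $\exp(Ce)$, $\exp(Cu_1),\dots,\exp(Cu_d)$, and that $N'$ lies in no proper parabolic subgroup of $N$. Then $N'=N$.
\end{lemma}

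\begin{proof}
Let $\bar N=N/\Rad(N)$, and let $N''$ be the identity component of the image of $N'$ in $\bar N$. Then $N''$ contains a maximal torus $\bar T$ of $\bar N$, and $\Lie(N'')$ contains a regular nilpotent element $e'$ of $\Lie(\bar N)$. Choose Borel subgroups $B''$ of $N''$ and $B$ of $\bar N$ with $\bar T\subseteq B''\subseteq B$. After conjugating $e'$ by an element of $N''$, we have $e'\in\Lie(B'')\subseteq\Lie(B)$. So $e'$ has a nonzero component in every simple root space of $(B,\bar T)$. Since $\Lie(N'')$ is stable under $\bar T$, it contains all these root spaces, and hence $B\subseteq N''$. Thus $N'\Rad(N)$ is parabolic in $N$, and by hypothesis it equals $N$.

The group $N'$ contains a maximal torus $T'$ of $N$, and $\Rad(N)\subseteq T'U$. Therefore $N'U=N$, and so $G'U=G$. The subgroup $(N'\cap U)[U,U]$ is normalized by $G'$ and by $U$, so it is normal in $G$. It contains a conjugate of each $\exp(Cu_j)$, and hence it equals $U$. As $U$ is nilpotent, this implies $N'\cap U=U$. Thus $N'=N$.
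\end{proof}

\subsection{Equations with large differential Galois group}

\begin{prop}\label{prop: key}
Let $K$ be rich. Let $G\subseteq\Gl_n$ be a connected algebraic group over $\bar k$, let $N$ be a connected closed normal subgroup, and let $\pi\colon G\to G/N$ be the quotient map. Suppose given
\begin{enumerate}[(i)]
\item a matrix $A_0\in\g(\bar K)$ with $\gal(d\pi(A_0)/\bar K)=G/N$;
\item a $K$-subspace $V\subseteq\n(\bar K)$ that spans $\n(\bar K)$ over $\bar K$;
\item a Picard-Vessiot extension $M/\bar K$ of rank less than $|K|$.
\end{enumerate}
Then there is an $A\in A_0+V$ with $\dim\gal(A/M)\geq\dim N$.
\end{prop}

\begin{proof}
Let $\mathcal F$ be a family of fewer than $|K|$ equations defining $M$. Enlarging $M$ cannot increase $\dim\gal(A/M)$. So, fixing a faithful representation of $G/N$, we may assume that $\mathcal F$ contains the equation $\de(y)=d\pi(A_0)y$.

We first construct $A$. Let $b_1,\dots,b_m\in V$ be a $\bar K$-basis of $\n(\bar K)$. Make the choices of Section~\ref{subsec: local} over $\bar k$, and write the $r=d+3$ polar parts in (\ref{eq: polar}) as $\xi_it^{-2}+\eta_it^{-1}$ with $\xi_i,\eta_i\in\n(\bar k)$. Expand
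\[
\xi_i=\sum_jx_{ij}b_j,\qquad\eta_i=\sum_jy_{ij}b_j,\qquad x_{ij},y_{ij}\in\bar K.
\]
Let $E$ be generated over $K_0$ by all the $x_{ij}$ and $y_{ij}$. Let $\Sigma$ be the set of entries of $A_0$, of the $b_j$, and of the matrices in $\mathcal F$. Then $|\Sigma|<|K|$, and Lemma~\ref{lemma: Taylor} provides embeddings $\phi_1,\dots,\phi_r$ of $F=E\bar k(\Sigma)$. By density there are $a_1,\dots,a_m\in K_0$ such that
\[
\phi_i(a_j)\equiv\phi_i(x_{ij})t^{-2}+\phi_i(y_{ij})t^{-1}\mod C_i[[t]]
\]
for all $i$ and $j$. Put $A=A_0+\sum_ja_jb_j$. This matrix lies in $A_0+V$ and in $\g(F)$. View $\bar C_i$ as an extension of $\bar k$ via $\phi_i$. Since $\phi_i(A_0)$ and the $\phi_i(b_j)$ have entries in $\bar C_i[[t]]$, we obtain
\begin{equation}\label{eq: congruence}
\phi_i(A)\equiv\xi_it^{-2}+\eta_it^{-1}\mod\g(\bar C_i[[t]]).
\end{equation}

Let $M(Y)$ be a Picard-Vessiot extension of $M$ for $A$, with $Y$ a point of $G$. Let $M_0\subseteq M$ be generated over $F$ by the fundamental solution matrices for $\mathcal F$. All these fields have constants $\bar k$, so $M_0$, $F(Y)$ and $M_0(Y)$ are Picard-Vessiot extensions of $F$. Use $Y$ to define the subgroups $G'=\gal(A/F)$ and $N'=\gal(A/M_0)$ of $G$. The surjection $\gal(M_0(Y)/F)\to G'$ maps the normal subgroup $\gal(M_0(Y)/M_0)$ onto $N'$, and so $N'$ is normal in $G'$. The matrix $\pi(Y)$ is a fundamental solution matrix for $d\pi(A)=d\pi(A_0)$. It therefore has entries in $M_0$, which gives $N'\subseteq N$. Moreover $\pi(G')=G/N$, by (i) and Lemma~\ref{lemma: base change}.

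By Lemma~\ref{lemma: extend}, each $\phi_i$ extends to a differential embedding $M_0\to C_i'((t))$ with $C_i'$ algebraically closed. By Lemma~\ref{lemma: base change}, the group $N'_{C_i'}$ contains a conjugate of $\gal(\phi_i(A)/C_i'((t)))$. Now apply Lemma~\ref{lemma: local} to (\ref{eq: congruence}). Part (c) shows that $N'$ lies in no proper parabolic subgroup of $N$. Parts (a) and (b) show that each of $T$, $\exp(\bar ke)$ and $\exp(\bar ku_j)$ can be conjugated into $N'$ over an extension of $\bar k$. By the Nullstellensatz, this can be done over $\bar k$. So $N'=N$ by Lemma~\ref{lemma: generation}. Finally, $M$ is algebraic over $M_0$, and hence
\[
\dim\gal(A/M)=\trdeg(M(Y)/M)=\trdeg(M_0(Y)/M_0)=\dim N.\qedhere
\]
\end{proof}

\section{Differential embedding problems and freeness}

In this section we prove the theorems from the introduction. Theorem~\ref{theo: main} reduces differential embedding problems over rich fields to a question about torsors in which the derivation plays no role. We apply it first to general fields of constants, and afterwards to absolute differential Galois groups.

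\subsection{Picard-Vessiot connections on torsors}

\begin{theo}\label{theo: main}
Let $K$ be a rich differential field with field of constants $k$. Let $G\onto H$ be an epimorphism of proalgebraic groups over $k$ with $\rank(H)<|K|$ and $\rank(G)\leq|K|$. Let $Q$ be an $H$-torsor over $K$ with a Picard-Vessiot connection, and let $P$ be a $G$-torsor that lifts $Q$. Then the connection extends to a Picard-Vessiot connection on $P$ if and only if $P$ is regular.
\end{theo}

\begin{proof}
We saw in Section~\ref{subsec: dgt} that regularity is necessary. Assume that $P$ is regular, and let $N$ be the kernel of $G\onto H$.

First suppose that $N$ is algebraic. Write $P=P_1\times_{Q_1}Q$ as in (\ref{eq: fiber}), for an epimorphism $\alpha\colon G_1\onto H_1$ of algebraic groups with kernel $N$. Let $L=K(Q)$, and let $M=L\bar K$ be a compositum in an algebraic closure of $L$. This is a Picard-Vessiot extension of $\bar K$ of rank less than $|K|$.

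Trivialize $P_1$, and hence $Q_1$, over $\bar K$, and let $A_0+V$ be the coset given by Lemma~\ref{lemma: connections}. The inclusion $K[Q_1]\subseteq L$ extends to a differential homomorphism
\[
\bar K[H_1]=K[Q_1]\otimes_K\bar K\to M.
\]
In other words, it defines a fundamental solution matrix $Z\in H_1(M)$ for $d\alpha(A_0)$. The field $\bar K(Z)=K(Q_1)\bar K$ has transcendence degree $\dim H_1$ over $\bar K$, so $\gal(d\alpha(A_0)/\bar K)$ has dimension $\dim H_1$. Since $G_1^0/N^0\to H_1^0$ is an isogeny, hypothesis (i) of Proposition~\ref{prop: key} holds for the groups $N^0\subseteq G_1^0$ over $\bar k$. We obtain an $A\in A_0+V$ with $\dim\gal(A/M)\geq\dim N$. It defines a connection on $P_1$ that extends the one on $Q_1$, and hence a connection on $P$ that extends the one on $Q$. We show that this is a Picard-Vessiot connection.

Let $\Omega=M(Y)$ be a Picard-Vessiot extension of $M$ for $A$, with $Y\in G_1(\Omega)$. The fundamental solution matrices $\alpha(Y)$ and $Z$ differ by an element of $H_1(\bar k)$. After multiplying $Y$ on the right by an element of $G_1(\bar k)$, we may assume that $\alpha(Y)=Z$. Then $Y$ defines a differential homomorphism $K[P_1]\to\Omega$ that restricts to the inclusion of $K[Q_1]$. So we get a homomorphism of differential $L$-algebras
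\[
\psi\colon R=K[P_1]\otimes_{K[Q_1]}L\to\Omega.
\]
The ring $R$ is a localization of the domain $K[P]$, and it is the coordinate ring of an $N$-torsor over $L$. Thus it is a finitely generated $L$-domain of dimension $\dim N$. On the other hand, $\Omega$ is generated by $\psi(R)$ and $\bar K$. So the transcendence degree of $\psi(R)$ over $L$ is $\trdeg(\Omega/M)\geq\dim N$. It follows that $\psi$ is injective. Hence $K(P)$ is a differential subfield of $\Omega$, and its constants lie in $\bar k$. As $P$ is regular, they lie in $k$.

Now let $N$ be arbitrary and put $\kappa=|K|$. Since $\rank(G)\leq\kappa$, there are coalgebraic subgroups $W_i$ of $G$, indexed by the ordinals $i<\kappa$, with trivial intersection. For $j\leq\kappa$ let $N_j=N\cap\bigcap_{i<j}W_i$, so that $N_0=N$ and $N_\kappa=1$. Each torsor $P/N_j$ is regular. For $j<\kappa$, the group $G/N_j$ is a closed subgroup of $H\times\prod_{i<j}G/W_i$, and so it has rank less than $\kappa$. The group $N_j/N_{j+1}$ embeds into $G/W_j$, and so it is algebraic. We construct compatible Picard-Vessiot connections on the torsors $P/N_j$ by transfinite induction. At successor ordinals we use the case already proved. At a limit ordinal $j$ we have $K[P/N_j]=\bigcup_{i<j}K[P/N_i]$, and taking the union introduces no new constants. The case $j=\kappa$ is the assertion.
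\end{proof}

\begin{cor}\label{cor: solvable}
Let $K$ be rich, and let $G$ be a proalgebraic group over $k$ of rank at most $|K|$.
\begin{enumerate}[(a)]
\item A differential embedding problem $(G\onto H,\ L/K)$ with $\rank(L/K)<|K|$ is solvable if and only if the torsor of $L/K$ lifts to a regular $G$-torsor. This is always the case if the problem is split with connected kernel.
\item $G$ is a differential Galois group over $K$ if and only if there is a regular $G$-torsor over $K$. This is always the case if $G$ is connected.
\end{enumerate}
\end{cor}

\begin{proof}
The equivalence in (a) follows from Theorem~\ref{theo: main}. If the problem is split and $Q$ is the torsor of $L/K$, then the section $H\to G$ induces a lift $P$ of $Q$. If the kernel is connected, then $P/G^0=Q/H^0$, and $P$ is regular by Lemma~\ref{lemma: regular}. Part (b) is the case $H=1$.
\end{proof}

\subsection{The inverse problem over general fields of constants}

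For disconnected groups we use a lemma of Borel and Serre: every algebraic group over a field of characteristic zero has a finite subgroup scheme that meets all its geometric connected components (\cite[Lemme~5.11]{BS64}; see also \cite[Theorem~1.1]{Bri15}).

\begin{cor}\label{cor: RIGP}
Let $K$ be rich. Then every algebraic group over $k$ is a differential Galois group over $K$ if and only if every finite group scheme over $k$ has a regular torsor over $K$.
\end{cor}

\begin{proof}
The condition is clearly necessary. Conversely, let $\Phi\subseteq G$ be finite and map onto $\pi_0(G)$, and let $P$ be the $G$-torsor induced by a regular $\Phi$-torsor. Then $P/G^0$ is a quotient of that $\Phi$-torsor. So $P$ is regular by Lemma~\ref{lemma: regular}, and Corollary~\ref{cor: solvable} applies.
\end{proof}

For a constant finite group, a regular torsor is the same as a Galois extension of $K$ with that group that is regular over $k$. So for $K=k(x)$, the condition in the corollary is the regular inverse Galois problem for finite group schemes.

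A field $k$ is \emph{large} if every smooth curve over $k$ with a rational point has infinitely many. We need the following theorem of Pop and Haran-Jarden (\cite{Pop96}, \cite{HJ98}). Let $K$ be a function field in one variable over a large field $k$, and let $E/K$ be a finite Galois extension whose group acts on a finite group $\Phi$. Then the embedding problem $\Phi\rtimes\gal(E/K)\onto\gal(E/K)$ has a proper solution field $E'$ such that every element of $E'$ that is algebraic over $k$ lies in $E$.

\begin{cor}\label{cor: large}
Suppose that $k$ is large, and that $K\neq k$ is finitely generated over $k$.
\begin{enumerate}[(a)]
\item If $\trdeg(K/k)=1$, then a differential embedding problem $(G\onto H,\ L/K)$ of finite type is solvable if and only if the torsor of $L/K$ lifts to some $G$-torsor. In particular, every split problem of finite type is solvable.
\item Every algebraic group over $k$ is a differential Galois group over $K$.
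\end{enumerate}
\end{cor}

\begin{proof}
(a) Let $Q$ be the torsor of $L/K$ and let $P'$ be a lift. By Corollary~\ref{cor: solvable}, it suffices to find a regular lift. The automorphisms of the torsor $P'$ over $Q$ form an algebraic group $N'$ over $K$, which acts simply transitively on the geometric fibers of $P'\to Q$. Let $\Phi\subseteq N'$ be a finite subgroup scheme that meets all geometric components. Choose a finite Galois extension $E/K$ such that $\Phi_E$ is constant and such that there is a point $p\in P'(E)$. Let $q\in Q(E)$ be its image.

The theorem just quoted gives a homomorphism
\[
\gal(\bar K/K)\to\Phi(E)\rtimes\gal(E/K),\qquad\sigma\mapsto(c_\sigma,\sigma|_E),
\]
that maps $\gal(\bar K/E\bar k)$ onto $\Phi(E)$. Let $P$ be the twist of $P'$ by the cocycle $(c_\sigma)$. This is again a lift of $Q$, and the orbit of $p\in P(\bar K)$ under $\gal(\bar K/E\bar k)$ is $\Phi(E)p$. This orbit meets every component of the fiber over $q$. Hence it meets every component of $P_{\bar K}$ that lies over the component of $Q_{\bar K}$ through $q$. As $Q$ is regular, $\gal(\bar K/K\bar k)$ permutes the components of $Q_{\bar K}$ transitively. It therefore permutes those of $P_{\bar K}$ transitively. Since $P$ is smooth, this means that $P$ is regular.

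(b) We use a trick of Kovacic, as in \cite{BHHP21}. Let $G$ be an algebraic group over $k$ and let $x\in K\smallsetminus k$. By (a), applied to $(k(x),d/dx)$, there is a regular $G^n$-torsor $P_1\times\dots\times P_n$ over $k(x)$ for every $n$. The quotients $P_i/G^0$ define linearly disjoint Galois extensions $E_1,\dots,E_n$ of $\bar k(x)$. The algebraic closure of $\bar k(x)$ in $K\bar k$ has finite degree. If $2^n$ exceeds this degree, then $E_i\cap K\bar k=\bar k(x)$ for some $i$. By Lemma~\ref{lemma: regular}, $P_i$ stays regular over $K$, and Corollary~\ref{cor: solvable} applies.
\end{proof}

\subsection{Free differential Galois groups}

From now on, the field of constants $k$ is algebraically closed. We write $\Gamma$ for the absolute differential Galois group of $K$. Every finite Galois extension of $K$ is a Picard-Vessiot extension, and so $\pi_0(\Gamma)=\gal(\bar K/K)$.

\begin{theo}\label{theo: free}
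Let $K$ be a rich differential field of cardinality $\kappa$ with algebraically closed field of constants. Then the following are equivalent:
\begin{enumerate}[(i)]
\item $\Gamma$ is the free proalgebraic group on some set.
\item $\Gamma$ is the free proalgebraic group on a set of cardinality $\kappa$.
\item $\gal(\bar K/K)$ is the free profinite group of rank $\kappa$.
\end{enumerate}
\end{theo}

\begin{proof}
If $\Gamma$ is free on $X$, then the $k$-vector space $\Hom(\Gamma,\Ga)$ has dimension $|X|$. This dimension is at most $\dim_kk[\Gamma]\leq\kappa$. It is at least $\kappa$, because $\Ga^\kappa$ is a quotient of $\Gamma$ by Corollary~\ref{cor: solvable}(b). So (i) and (ii) are equivalent. Restricting the universal property to finite groups shows that (ii) implies (iii).

Assume (iii). We verify the condition of Theorem~\ref{theo: criterion}. Let $(G\onto H,\ L/K)$ be a differential embedding problem with algebraic kernel $N$ and $\rank(L/K)<\kappa$, and let $Q$ be the torsor of $L/K$. Then $Q/H^0=\spec(L_0)$ for a Galois extension $L_0/K$ with group $\pi_0(H)$. This profinite group has fewer than $\kappa$ open normal subgroups, and $\pi_0(G)\onto\pi_0(H)$ has finite kernel. For the free profinite group of rank $\kappa$, every embedding problem with these two properties has a proper solution (\cite[Theorem~3.5.9]{RZ10}). So there is a Galois extension $E/K$ containing $L_0$ whose group is $\pi_0(G)$, compatibly with the maps to $\pi_0(H)$. Then
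\[
Q'=Q\times_{\spec(L_0)}\spec(E)\quad\text{is a torsor under}\quad H'=H\times_{\pi_0(H)}\pi_0(G).
\]
As $G^0$ maps onto $H^0$, the map $G\to H'$ is an epimorphism. Its kernel $N\cap G^0$ is algebraic.

By (iii), the field $K$ has cohomological dimension at most one. Over such a field, torsors lift along every epimorphism of algebraic groups (\cite[III.2.4, Corollary~2]{Ser97}). In view of (\ref{eq: fiber}), the torsor $Q'$ lifts to a $G$-torsor $P$. Then $P$ lifts $Q$, and $P$ is regular by Lemma~\ref{lemma: regular} because $P/G^0=\spec(E)$. So the embedding problem is solvable by Corollary~\ref{cor: solvable}(a), and (ii) follows.
\end{proof}

The absolute Galois group of a function field $K$ in one variable over an algebraically closed field is free of rank $|K|$ (\cite{Dou64}, \cite{Har95}, \cite{Pop95}). This leads to the next result. Its case $F=k$ gives Matzat's conjecture.

\begin{cor}\label{cor: function fields}
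Let $K$ be a differential field with nonzero derivation and algebraically closed field of constants. Suppose that $K$ is a finitely generated, nonalgebraic field extension of a differential subfield $F$. Then $\Gamma$ is free if and only if $\trdeg(K/F)=1$ and $K$ contains an algebraic closure of $F$.
\end{cor}

\begin{proof}
The field $K$ is rich, so the condition is sufficient by Theorem~\ref{theo: free}. For the converse, let $x_1,\dots,x_m$ be a transcendence basis of $K/F$, and let $D$ be the algebraic closure of $F(x_1,\dots,x_{m-1})$ in $K$. If the condition fails, then $D$ is not algebraically closed. Let $C$ be the residue field of a place of $K/D$. Since $D$ contains $\bar\QQ$, the Artin-Schreier theorem shows that its finite extension $C$ is not algebraically closed either. The decomposition group at this place is isomorphic to $\hat\ZZ\times\gal(\bar C/C)$. So for some prime $\ell$, the group $\gal(\bar K/K)$ contains the product of $\ZZ_\ell$ and a nontrivial procyclic pro-$\ell$ group. This product has cohomological dimension greater than one. Hence $\gal(\bar K/K)$ is not free, and neither is $\Gamma$.
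\end{proof}

\begin{cor}\label{cor: Riemann}
Let $K$ be the field of meromorphic functions on a connected Riemann surface $X$, with the derivation given by a nonzero meromorphic vector field. Then $\Gamma$ is the free proalgebraic group on a set of cardinality $|\C|$.
\end{cor}

\begin{proof}
By Corollary~\ref{cor: function fields}, we may assume that $X$ is not compact. By Proposition~\ref{prop: examples}(b) and Theorem~\ref{theo: free}, we have to show that $\gal(\bar K/K)$ is free of rank $|\C|$. A profinite group is free of infinite rank $\kappa$ if every finite embedding problem for it with nontrivial kernel has exactly $\kappa$ proper solutions (\cite[Theorem~25.1.7]{FJ08}). In our case there are at most $|K|=|\C|$ solutions.

Finite Galois extensions of $K$ correspond to connected finite Galois branched coverings of $X$, with closed discrete branch locus (\cite[Sections~8 and~26]{For81}). Consider such a covering with group $\Psi$, and an epimorphism $\Phi\onto\Psi$ of finite groups whose kernel has order $r+1\geq2$. Let $X^\circ$ be the complement of the branch locus. This surface is not compact, so $\pi_1(X^\circ)$ is free and the monodromy $\pi_1(X^\circ)\to\Psi$ lifts to $\Phi$.

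Let $\Delta\subseteq X^\circ$ be any set of $r$ points, and join these points to infinity by disjoint properly embedded rays. Van Kampen's theorem shows that $\pi_1(X^\circ\smallsetminus\Delta)$ is the free product of a subgroup that maps isomorphically onto $\pi_1(X^\circ)$ and the free group on $r$ loops around the points of $\Delta$. Use the lifted monodromy on the first factor, and send the $r$ loops to the $r$ nontrivial elements of the kernel. This defines a surjection onto $\Phi$, and hence a proper solution whose branch locus meets $X^\circ$ exactly in $\Delta$. Varying $\Delta$ gives $|\C|$ solutions.
\end{proof}

\begin{rem}\label{rem: sharp}
Theorems~\ref{theo: main} and~\ref{theo: free} do not hold for all differential fields with nonzero derivation, and the finiteness in Proposition~\ref{prop: examples}(a) cannot be dropped. To see this, start with $F_0=\bar\QQ(x)$. Suppose that $F_n$ is countable, with constants $\bar\QQ$ and with free absolute Galois group of countably infinite rank. Let $F_n'$ be the Picard-Vessiot extension generated by antiderivatives of all elements of $F_n$. Its group is connected, so $F_n$ is algebraically closed in $F_n'$. Thus the restriction map from the absolute Galois group of $F_n'$ to that of $F_n$ is surjective, and by freeness it has a section. Let $F_{n+1}$ be the fixed field of the image of this section. It has constants $\bar\QQ$, and restriction identifies its absolute Galois group with that of $F_n$.

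The union $K=\bigcup_nF_n$ is countable, has constants $\bar\QQ$, and has free absolute Galois group of countably infinite rank. But $\de(K)=K$, so $\Ga$ is not a differential Galois group over $K$. Since $\Gamma\neq1$, it follows that $\Gamma$ is not free.
\end{rem}

By Corollary~\ref{cor: function fields}, the group $\Gamma$ is not free for function fields of varieties of dimension at least two. Our last result shows that one consequence of freeness nevertheless persists.

\begin{theo}\label{theo: independent}
Let $\de_1$ and $\de_2$ be derivations of a field $K$ with the same algebraically closed field of constants, such that $(K,\de_1)$ and $(K,\de_2)$ are rich. Then their absolute differential Galois groups are isomorphic.
\end{theo}

\begin{proof}
Let $\kappa=|K|$, and list the square matrices over $K$ as $(A_j)_{j<\kappa}$. We construct a projective system of groups $G_j$ and $G_j$-torsors $P_j$, for $j\leq\kappa$, each torsor lifting the earlier ones. Each $P_j$ will carry a Picard-Vessiot connection for $\de_1$ and one for $\de_2$, extending the earlier connections.

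Start with $G_0=1$, and pass to the limit at limit ordinals. Given $P_j$ with $j<\kappa$, form the Picard-Vessiot extension of $(K(P_j),\de_1)$ for $\de_1(y)=A_jy$. It is a Picard-Vessiot extension of $(K,\de_1)$, and its torsor $P'$ is a regular lift of $P_j$. By Theorem~\ref{theo: main}, the connection for $\de_2$ extends to a Picard-Vessiot connection on $P'$. Repeating this step for $P'$ with the roles of $\de_1$ and $\de_2$ exchanged gives $P_{j+1}$. The algebra $k[G_{j+1}]$ is finitely generated over $k[G_j]$. So all groups that occur before stage $\kappa$ have rank less than $\kappa$, as Theorem~\ref{theo: main} requires.

For $i=1,2$, the field $K(P_\kappa)$ is a Picard-Vessiot extension of $(K,\de_i)$ with group $G_\kappa$, and it contains a fundamental solution matrix for every equation $\de_i(y)=A_jy$. Hence $G_\kappa$ is the absolute differential Galois group for both derivations.
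\end{proof}

\end{document}
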